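\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Db}{\mathrm{D}^{b}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\mut}{\sim_{\mathrm{mut}}}

\title{Quiver mutations and plane curve singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the 1970s, A'Campo and Gusein-Zade attached a diagram to every real morsification of a plane curve singularity (the Dynkin diagrams of types $A$, $D$, $E$ come from simple singularities). Fomin, Pylyavskyy, Shustin and Thurston oriented these diagrams and conjectured that two of the resulting quivers are mutation equivalent if and only if the singularities have the same topological type. We prove the ``only if'' part of their conjecture, for any number of branches and for all real morsifications. We also show that the Fukaya--Seidel category is a complete topological invariant of a plane curve singularity, although its Euler form is known not to be.
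\end{abstract}

\maketitle

\section{Introduction}

Cluster algebras were introduced by Fomin and Zelevinsky \cite{FZ02}, and their combinatorics is governed by quiver mutation. By the finite type classification \cite{FZ03}, a Dynkin diagram is determined by the mutation class of any of its orientations.

Barot and Marsh \cite{BM15} showed that every quiver in such a class gives a presentation of the Weyl group. Analogous results were obtained for affine Weyl groups by Felikson and Tumarkin \cite{FT16}, for braid groups by Grant and Marsh \cite{GM17}, and for Boolean reflection monoids by Duan, Li and Luo \cite{DLL}. These works lead to a general question: beyond the Dynkin case, which classical object does a mutation class determine?

Simply laced Weyl groups are the monodromy groups of the simple singularities. For an arbitrary plane curve singularity, A'Campo \cite{AC75} and Gusein-Zade \cite{GZ74} constructed a diagram from the zero set $D$ of a real morsification. Fomin, Pylyavskyy, Shustin and Thurston \cite{FPST} turned this diagram into a quiver $Q(D)$. Their main conjecture says that $Q(D)$ and $Q(D')$ are mutation equivalent if and only if the two singularities have the same complex topological type.

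They proved the conjecture for simple singularities and obtained partial results on the ``if'' part. In the other direction, the diagram itself determines the topological type, by Balke and Kaenders \cite{BK96} and Leviant and Shustin \cite{LS18}. The difficulty is that a mutation sequence may pass through quivers which come from no morsification.

An irreducible singularity is determined by its Alexander polynomial, so in that case a linear invariant suffices; compare the invariants of Fomin and Neville \cite{FN}. We recall that an argument of this kind, for irreducible singularities and malleable divides and using a graded Ginzburg algebra, has been announced by Casals. We have not been able to check this reference, and we claim no novelty for that case. With two branches, even the integral Seifert form fails to determine the topological type, by Du Bois and Michel \cite{DM94}.

The aim of this paper is to prove that the mutation class of $Q(D)$ always determines the topological type, see Theorem \ref{main}. We do not prove the converse.

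We attach an algebra $\Lambda(D)$ to $D$, whose derived category is the Fukaya--Seidel category of the singularity. Using the graded mutations of Amiot and Oppermann \cite{AO14}, we show that mutation equivalent quivers give derived equivalent algebras. We then prove that two such algebras are derived equivalent exactly when the singularities have the same topological type, see Theorem \ref{torelli}.

The key step is Theorem \ref{braidthm}. It says that the vanishing cycles of a positive braid containing a full twist can be recognized from intersection numbers along their Hurwitz orbit. These curves are classical, and Baader, Lewark and Liechti \cite{BLL18} recovered the link from their intersection graph together with its plane embedding. In our situation no embedding is given. The link between curve configurations and rigid potentials was developed for positive braids by Casals and Gao \cite{CG24}.

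Section \ref{prelim} collects background material. Section \ref{braids} treats positive braids. Section \ref{results} contains the definitions of $Q(D)$ and $\Lambda(D)$ and the main theorems. In Section \ref{objects} we turn exceptional objects into curves, and in Section \ref{scan} we study a convenient morsification for each topological type. The main theorems are proved in Section \ref{proofs}.

\section{Preliminaries}\label{prelim}

Algebras, categories and equivalences are linear over $\mathbb C$.

\subsection{Mutation of quivers with potential}
Let $Q$ be a finite quiver without loops or $2$-cycles. The mutation at a vertex $k$ adds an arrow $i\to j$ for each path $i\to k\to j$, reverses the arrows at $k$, and cancels $2$-cycles. We write $Q\mut Q'$ if a sequence of mutations turns $Q$ into a quiver isomorphic to $Q'$.

A potential on $Q$ is \emph{rigid} if every oriented cycle is cyclically equivalent to an element of the Jacobian ideal. A mutation of a rigid quiver with potential is rigid, and its quiver is the mutation of $Q$, see \cite[Sections 6--8]{DWZ08}.

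Let $\Lambda$ be an algebra of global dimension at most $2$, given by an acyclic quiver and a minimal set of relations $r_e$. Add an arrow $e$ opposite to each $r_e$, and put $S=\sum_e e\,r_e$. Let $d$ be the grading in which the new arrows have degree $1$ and the old ones have degree $0$. We call $(Q,S,d)$ the graded quiver with potential of $\Lambda$, and write $\Pi(\Lambda)$ for the path algebra of $Q$ modulo the cyclic derivatives of $S$.

Graded left mutation \cite[Section 6]{AO14} is the mutation of \cite{DWZ08} together with a rule for degrees which keeps the potential homogeneous of degree $1$. Two gradings \emph{differ by a coboundary} if their difference on each arrow $i\to j$ is $c(j)-c(i)$, for an integer valued function $c$.

\begin{theorem}[{\cite[Sections 5 and 6]{AO14}}]\label{AO}
Let $\Lambda$, $\Lambda'$ be as above, with $\Pi(\Lambda)$ and $\Pi(\Lambda')$ finite dimensional and $S$ rigid. Suppose that a sequence of graded left mutations takes $(Q,S,d)$ to $(Q',S',d')$, up to graded right equivalence and a coboundary. Then $\Db(\Lambda)\simeq\Db(\Lambda')$.
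\end{theorem}

\begin{lemma}\label{invariance}
Let $\Lambda$, $\Lambda'$ be derived equivalent algebras as above. If $\Pi(\Lambda)$ is finite dimensional and $S$ is rigid, then the same holds for $\Lambda'$.
\end{lemma}
\begin{proof}
Let $\nu$ be the Serre functor and $\nu_2=\nu[-2]$. By \cite{Ke11},
\[
\Pi(\Lambda)=\bigoplus_{k\ge0}\Hom(\Lambda,\nu_2^{-k}\Lambda)=H^0(\mathbf\Pi),
\]
where the $3$-Calabi--Yau completion $\mathbf\Pi$ is a dg algebra in non-positive degrees whose Morita class depends only on $\Db(\Lambda)$.

The functor $\nu_2^{-1}$ preserves $\mathrm D^{\le0}$. If $\Pi(\Lambda)$ is finite dimensional, some power of $\nu_2^{-1}$ maps $\mathrm D^{\le0}$ into $\mathrm D^{\le-1}$. Then, for every object $E$, we have $\Hom(E,\nu_2^{-k}E)=0$ for large $k$. So $\Pi(\Lambda')$ is finite dimensional.

For finite dimensional $\Pi$, rigidity means that $\dim\Pi/[\Pi,\Pi]$ equals the number of vertices. Since $\Pi/[\Pi,\Pi]=\HH_0(\mathbf\Pi)$, both numbers are derived invariants.
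\end{proof}

\subsection{Collections of curves}
A \emph{surface} is compact, connected and oriented, with non-empty boundary. Homology has coefficients in $\mathbb Z/2$ unless stated otherwise. Simple closed curves are unoriented and are considered up to isotopy. We write $i(a,b)$ for the geometric intersection number and $T_a$ for the right-handed Dehn twist. For the bigon criterion and the Alexander method, see \cite{FM12}.

A \emph{collection} on a surface $F$ is a sequence $\gamma=(\gamma_1,\dots,\gamma_n)$ of simple closed curves with linearly independent classes in $H_1(F)$. It is \emph{full} if these classes form a basis. Its \emph{monodromy} is the mapping class $h(\gamma)=T_{\gamma_1}\cdots T_{\gamma_n}$ relative to $\partial F$. A \emph{Hurwitz move} replaces two consecutive terms $(a,b)$ by $(T_ab,a)$ or by $(b,T_b^{-1}a)$.

Two collections are \emph{equivalent} if they are related by Hurwitz moves and an orientation preserving homeomorphism. Exchanging two consecutive disjoint curves is a Hurwitz move. Moving the first curve to the end is also an equivalence: pass to $(T_{\gamma_1}\gamma_2,\dots,T_{\gamma_1}\gamma_n,\gamma_1)$ and apply $T_{\gamma_1}^{-1}$.

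\begin{definition}
Two collections of the same length, possibly on different surfaces, are \emph{similar} if they have the same matrix of geometric intersection numbers after any sequence of Hurwitz moves is applied to both. A full collection $\gamma$ on $F_0$ is \emph{recognizable} if every collection similar to $\gamma$, on any surface $F$, is the image of $\gamma$ under an orientation preserving embedding $F_0\to F$.
\end{definition}

Recognizability is invariant under equivalence, because such embeddings commute with Hurwitz moves. Deleting the $j$-th term from two similar collections gives similar collections, because Hurwitz moves can bring this term to the end without changing the others.

\begin{lemma}\label{subsurface}
Let $N$ be a connected subsurface of the interior of $F$. If $H_1(N)\to H_1(F)$ is surjective, then each complementary component is a disc or a collar of a component of $\partial F$. If the map is injective, then no complementary component is a disc.
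\end{lemma}
\begin{proof}
In the first case $H_1(F,N)=0$, so $H_1(Z,Z\cap N)=0$ for the closure $Z$ of each complementary component. Thus $Z\cap N$ is one circle and generates $H_1(Z)$, so $Z$ is a disc or a collar. In the second case, the boundary of a complementary disc would vanish in $H_1(N)$. It would then be all of $\partial N$, and $F$ would be closed.
\end{proof}

\subsection{Fukaya categories of surfaces}\label{fukaya}
Fix a line field on $F$ and one marked interval on each boundary component. Arcs have their ends in the marked intervals. Let $\mathcal F$ be the associated partially wrapped Fukaya category \cite{HKK17,LP20}. It is a triangulated category with an $A_\infty$-enhancement, and all spaces $\Hom^*$ are finite dimensional. We use the following standard facts.

\begin{enumerate}
\item[(F1)] The indecomposable objects are classified by the isotopy classes of graded admissible arcs, and of graded primitive closed curves with an indecomposable local system \cite[Theorem 4.3]{HKK17}. These arcs and curves may be immersed.

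\item[(F2)] For non-isotopic arcs or curves in minimal position, with local systems of rank one, $\Hom^*$ has a basis given by the intersection points and, for two arcs, the paths in the marked intervals. The composition $\Hom^*(b,c)\otimes\Hom^*(a,b)\to\Hom^*(a,c)$ for closed curves counts, with non-zero weights, the immersed triangles with sides on $a,b,c$ in counterclockwise order. A closed curve with minimal self-intersection number $s$ and an indecomposable local system of rank $r$ has $\dim\operatorname{End}^*=2r+2sr^2$. See \cite{Se08,AS21,OPS}.

\item[(F3)] For closed curves there are traces $\Hom^1(a,a)\to\mathbb C$ for which composition gives perfect, graded symmetric pairings $\Hom^*(a,b)\otimes\Hom^{1-*}(b,a)\to\mathbb C$, see \cite{Se08}.

\item[(F4)] Let $a$ be a homologically non-trivial simple closed curve with a local system of rank one, and let $Y$ be an embedded arc or curve. The cone of the evaluation $\Hom^*(a,Y)\otimes a\to Y$ is supported on $T_aY$. This is Seidel's exact triangle \cite{Se08}.
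\end{enumerate}

\section{Some new results on positive braids}\label{braids}

\subsection{The surface of a positive word}
Let $w$ be a positive word in $\sigma_1,\dots,\sigma_{m-1}$ in which every letter occurs. Take $m$ oriented discs, and join the discs $i$ and $i+1$ by one band for each occurrence of $\sigma_i$. The bands respect the orientations, and their feet occur counterclockwise on each disc in the order of the word. The resulting surface $F(w)$ depends only on the cyclic word.

The bands of $\sigma_i$ form the $i$-th \emph{column}. We picture them as points on a circle. Two bands $e,e'$ of one column determine a simple closed curve $(e,e')$ running through both, which we picture as a chord. Disjoint chords give disjoint curves. If $e,e',e''$ are in cyclic order, then $(e,e')$ and $(e',e'')$ meet once, and
\begin{equation}\label{chord}
T_{(e,e')}(e',e'')=(e,e'').
\end{equation}
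Curves from adjacent columns meet once if their feet alternate on the common disc, and are disjoint otherwise. Curves from more distant columns are disjoint.

Let $\gamma(w)$ list the curves $(e_1,e_2),\dots,(e_{k-1},e_k)$ column after column, where $e_1,\dots,e_k$ are the bands of a column in the order of $w$. It is a full collection.

More generally, an \emph{ordered tree} in a column is a non-crossing spanning tree of chords, totally ordered in the following way: if $a$ precedes $b$ and they have a common end, then $T_ab$ is the third side of their triangle, as in \eqref{chord}.

\begin{lemma}\label{trees}
Choose an ordered tree in each column and list the columns in any order. The resulting collection is equivalent to $\gamma(w)$.
\end{lemma}
\begin{proof}
The ordered trees on $k$ points are the factorizations of a fixed $k$-cycle into $k-1$ transpositions \cite{GY02}, and Hurwitz moves are classically transitive on these. By \eqref{chord}, the moves on transpositions agree with the moves on curves. Only adjacent columns meet. Hence, as for Coxeter elements of type $A$, any two orders of the columns are related by exchanges of disjoint blocks and cyclic rotations.
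\end{proof}

\begin{lemma}\label{moves}
The equivalence class of $\gamma(w)$ is invariant under cyclic rotation of $w$ and under the braid relations.
\end{lemma}
\begin{proof}
Rotation is covered by Lemma \ref{trees}, and exchanging distant letters changes nothing.

Let $w_0$ contain consecutive letters $\sigma_i\sigma_{i+1}$, with bands $e,f$. Let $w$ be obtained by inserting $\sigma_i$ just after them, with band $e'$. Let $w'$ be obtained by inserting $\sigma_{i+1}$ just before them, with band $f'$. The curves $(e,e')$ and $(f',f)$ each meet $F(w_0)$ in one arc. Slide an end of the first arc along $e$, and an end of the second along $f$. Both become the arc in disc $i+1$ which cuts off the feet of $e$ and $f$. This identifies $F(w)$ with $F(w')$, fixes the curves in $F(w_0)$, and takes $(e,e')$ to $(f',f)$.

Insert this curve into $\gamma(w_0)$ between the columns $i$ and $i+1$. As the last chord of column $i$, it completes an ordered tree for $w$. As the first chord of column $i+1$, it completes an ordered tree for $w'$. Now apply Lemma \ref{trees}.
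\end{proof}

\subsection{Recognizable braids}
We call $w$ \emph{recognizable} if $\gamma(w)$ is.

\begin{lemma}\label{tripod}
Let $\gamma$ be a full collection whose intersection numbers form the adjacency matrix of a tree of type $A$ or $D$. Then $\gamma$ is recognizable.
\end{lemma}
\begin{proof}
By Lemma \ref{subsurface}, the surface is a regular neighbourhood of the union of the curves. After the curves are oriented, such a neighbourhood is determined by the signs of the crossings and their cyclic order on each curve.

Let $X$ have the same intersection numbers. At most one curve has three crossings, and we orient it so that their cyclic order agrees with that in $\gamma$. Moving along the tree, we orient the other curves so that the signs agree. The two neighbourhoods are then homeomorphic as required.
\end{proof}

For $m\ge3$, call $w$ \emph{prime} if for each $j\le m-2$ it contains $\sigma_j\sigma_{j+1}\sigma_j\sigma_{j+1}$ or $\sigma_{j+1}\sigma_j\sigma_{j+1}\sigma_j$ as a subsequence. This property is invariant under rotation. It implies that the union of the curves of $\gamma(w)$ is connected, since the trees of adjacent columns must cross in their common disc.

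\begin{lemma}\label{leaf}
If $w$ is prime and $w\sigma_i$ is recognizable, then $w\sigma_i^2$ is recognizable.
\end{lemma}
\begin{proof}
Let $e_{-1},e_0$ be the last two bands of $\sigma_i$ in $w$, and let $e_1,e_2$ be the new bands. Put $u=(e_0,e_1)$ and $v=(e_1,e_2)$. The arc of $v$ in $F(w\sigma_i)$ is isotopic to a cocore of $e_1$. So $F(w\sigma_i^2)$ is obtained by plumbing an annulus with core $v$ across $e_1$. The curve $v$ meets $u$ once and is disjoint from $F(w)$.

Let $X$ be a collection on $F$ similar to $\gamma(w\sigma_i^2)$, and let $Y$ be its term corresponding to $v$. By hypothesis, an embedding $\varphi:F(w\sigma_i)\to F$ gives all the other terms. Put $N=\varphi(F(w))$. By Lemma \ref{subsurface}, the curves of $\varphi(\gamma(w))$ cut $N$ into discs and collars. The curve $Y$ has intersection number zero with each of them, so it can be moved off $N$.

The curve $\varphi(u)$ consists of one arc in $N$ and one arc $a$ outside. Choose $Y$ outside $N$ with the fewest crossings with $a$. Suppose that there is more than one. Since $i(Y,\varphi(u))=1$, the two curves bound a bigon. Its side on $\varphi(u)$ either lies in $a$ or contains the whole arc in $N$. In the first case the bigon misses $N$, and we can reduce the number of crossings. In the second case the closed curve $\varphi(e_{-1},e_0)$ crosses the boundary of the bigon exactly once. Both are impossible.

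Thus $Y$ crosses $a$ once. After narrowing the band $\varphi(e_1)$, we can extend $\varphi$ over the plumbed annulus so that $\varphi(v)=Y$.
\end{proof}

Let $\Delta$ denote the positive half twist on $m$ strands.

\begin{theorem}\label{braidthm}
For every $m\ge2$ and every positive word $v$, the word $\Delta^2v$ is recognizable.
\end{theorem}
\begin{proof}
For $m=2$ this is Lemma \ref{tripod}. Let $m\ge3$, put $\kappa=\sigma_1\cdots\sigma_{m-1}$, and write $\beta_{k,j}=\kappa^k\sigma_1\cdots\sigma_j$. Then $\beta_{k,m-1}=\beta_{k+1,0}$ and $\beta_{m,0}=\Delta^2$. We use Lemma \ref{moves} freely. Since $\sigma_{i+1}\kappa=\kappa\sigma_i$, for $0\le j\le m-2$ we may replace $\beta_{k,j+1}$ by
\begin{equation}\label{square}
\kappa^{k-1}\sigma_1\cdots\sigma_{j+1}\kappa=\kappa^{k-1}\,\sigma_1^2\,(\sigma_2\cdots\sigma_{m-1})(\sigma_1\cdots\sigma_j).
\end{equation}

{\bf Step 1.} The word $\beta_{2,2}$ is recognizable. By \eqref{square} we may use $\kappa\sigma_1\kappa\sigma_1$. The feet on its second disc are in the order $g_1,h_1,g_2,g_3,h_2,g_4$, with the $g$'s in the first column. In that column choose the tree $(g_2,g_3),(g_3,g_4),(g_4,g_1)$. The curve $(h_1,h_2)$ meets only $(g_3,g_4)$ among these. Each further column has one curve, which meets the curve of the preceding column once. We obtain a tree of type $D_{m+1}$, and Lemma \ref{tripod} applies.

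{\bf Step 2.} The word $\Delta^2$ is recognizable. Deleting one letter of $\sigma_1^2$ in \eqref{square} leaves $\beta_{k,j}$. Deleting both leaves a word which is prime if $k\ge3$, and also if $k=2$ and $j\ge2$. In these cases Lemma \ref{leaf} leads from $\beta_{k,j}$ to $\beta_{k,j+1}$. Starting from Step 1, we reach $\beta_{m,0}$.

{\bf Step 3.} If $\Delta^2v$ is recognizable, then so is $\Delta^2v\sigma_i$. Write $\Delta v=v^*\Delta$ and $\Delta=\Delta_i\sigma_i$ with positive words $v^*$ and $\Delta_i$. Then $\Delta^2v=w\sigma_i$, where $w=\Delta v^*\Delta_i$. The word $\Delta=\sigma_1(\sigma_2\sigma_1)(\sigma_3\sigma_2\sigma_1)\cdots$ contains each $\sigma_j\sigma_{j+1}\sigma_j$ as a subsequence. The reduced word $\Delta_i$ contains every letter, because its length exceeds $\binom{m-1}{2}$. So $w$ is prime, and Lemma \ref{leaf} applies.
\end{proof}

\section{Main results on plane curve singularities}\label{results}

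\subsection{Divides and their quivers}
We follow \cite{FPST}. Let $f(x,y)$ be a real germ with an isolated complex critical point at the origin, and with $f(0,0)=0$. A \emph{real morsification} is a small real deformation of $f$ whose critical points in the Milnor ball are all real and non-degenerate, with all saddles on the zero level. Its real zero set in the Milnor disc is its \emph{divide} $D$. All divides in this paper arise in this way. A \emph{region} is a component of the complement of $D$ which does not meet the boundary. Each region is a disc, and has type $\ominus$ or $\oplus$ according to the sign of the function.

Replace each node of $D$ by a small circle. We obtain a trivalent plane graph $\Gamma(D)$, whose bounded faces are the regions and the new discs. The new discs have type $\bullet$. The quiver $Q(D)$ has one vertex for each bounded face and one arrow across each edge separating two bounded faces, oriented by the rule
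\[
\ominus\longrightarrow\bullet\longrightarrow\oplus\longrightarrow\ominus .
\]
Replacing $f$ by $-f$ reverses all arrows.

A \emph{triangle} of $Q(D)$ is a $3$-cycle dual to a vertex of $\Gamma(D)$. Let $K(D)$ be the plane complex formed by $Q(D)$ and its triangles. It is connected, as is every Dynkin diagram of a singularity \cite{AGV}. It contains the interior of each of its cycles, since a cycle encloses only bounded faces. Hence $K(D)$ is contractible.

Thicken $\Gamma(D)$ to an oriented surface $F(D)$ so that at each vertex the corners have types $\ominus,\bullet,\oplus$ in counterclockwise order. Here the unbounded faces also carry their signs. This order agrees with the planar one at exactly one end of each edge joining two vertices. The boundary of each bounded face gives a simple closed curve on $F(D)$, and two such curves cross once along each common edge. Let $\gamma(D)$ list the curves of type $\ominus$, then those of type $\bullet$, then those of type $\oplus$. If $D$ is a circle, then $F(D)$ is an annulus.

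\begin{theorem}[\cite{AC75,GZ74,AC99}, and \cite{AGV,LR76}]\label{classical}
\leavevmode
\begin{enumerate}
\item The surface $F(D)$ is the Milnor fibre, and $\gamma(D)$ is a distinguished collection of vanishing cycles. In particular, it gives a basis of $H_1(F(D);\mathbb Z)$, and $h(\gamma(D))$ is the monodromy of the Milnor open book.
\item Distinguished collections of singularities of the same topological type are equivalent.
\end{enumerate}
\end{theorem}

Part (2) holds because the distinguished collections of one singularity are equivalent, and plane curve singularities of the same topological type are joined by a $\mu$-constant family.

\subsection{Algebras determined by divides}
Each path $\ominus\to\bullet\to\oplus$ lies in exactly one triangle. Each arrow $e:\oplus\to\ominus$ crosses an edge of $D$ and lies in exactly two triangles, one at each end of that edge. Let $r_e$ be the difference of the two paths which complete $e$ to these triangles. The elements $r_e$ are linearly independent.

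\begin{definition}
The algebra $\Lambda(D)$ is given by the vertices of $Q(D)$, the arrows $\ominus\to\bullet$ and $\bullet\to\oplus$, and the relations $r_e=0$.
\end{definition}

Its quiver has no path of length $3$, so its global dimension is at most $2$. Its graded quiver with potential has underlying quiver $Q(D)$ and potential $S(D)=\sum_e e\,r_e$. The indecomposable projective modules form a full exceptional sequence $P(D)=(P_1,\dots,P_n)$, indexed like $\gamma(D)$. Our convention is that paths from $i$ to $j$ give maps $P_i\to P_j$.

\begin{theorem}\label{main}
Let $D$ and $D'$ be the divides of real morsifications of two plane curve singularities. If $Q(D)\mut Q(D')$, then the singularities have the same complex topological type.
\end{theorem}

\begin{theorem}\label{torelli}
The two singularities have the same complex topological type if and only if $\Db(\Lambda(D))$ and $\Db(\Lambda(D'))$ are equivalent as triangulated categories.
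\end{theorem}

The proofs are in Section \ref{proofs}. By Lemma \ref{directed}, the category $\Db(\Lambda(D))$ is the Fukaya--Seidel category of the singularity, and by Lemma \ref{existence} every topological type has a divide.

\subsection{Reflection groups}
Let $s_i$ be the reflection of $K_0(\Lambda(D))$ in $[P_i]$ for the symmetrized Euler form, and let $W(D)=\langle s_1,\dots,s_n\rangle$. For a simple singularity this is the Weyl group. Let $G(D)$ be the group generated by the Dehn twists along $\gamma(D)$.

\begin{corollary}
If $Q(D)\mut Q(D')$, then there are isomorphisms $W(D)\cong W(D')$ and $G(D)\cong G(D')$ under which the two sequences of generators differ by Hurwitz moves $(a,b)\mapsto(aba^{-1},a)$ and their inverses.
\end{corollary}
\begin{proof}
By Theorems \ref{main} and \ref{classical}, the collections $\gamma(D)$ and $\gamma(D')$ are equivalent. This proves the claim for $G$. For $W$, use Corollary \ref{converse} below and note that mutations of exceptional sequences act on the associated reflections by Hurwitz moves.
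\end{proof}

\subsection{Two examples}
\begin{example}
The divide of $x(x^2+y^2-s^2)$ has two nodes and two regions. Its quiver consists of two triangles with a common arrow, and its algebra is the commutative square. Mutating at $\ominus$ and then at $\oplus$ gives three arrows with a common target. This is the quiver of $xy(s-x-y)$. Both singularities have type $D_4$.
\end{example}

\begin{example}
Du Bois and Michel \cite{DM94} found singularities with two branches which have different topological types but isomorphic integral Seifert forms. The exchange matrices of their quivers are therefore congruent over $\mathbb Z$, and their reflection groups are isomorphic. By Theorem \ref{main}, the quivers are not mutation equivalent, whichever morsifications are chosen.
\end{example}

\section{Exceptional objects and curves}\label{objects}

Since $\gamma(D)$ is an integral basis, there is a line field on $F(D)$ for which all its curves have winding number zero. Let $\mathcal F$ be the corresponding Fukaya category. The first lemma is a standard computation; see \cite{Kea15} for examples.

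\begin{lemma}\label{directed}
Give the curves $\gamma_i$ of $\gamma(D)$ arbitrary gradings and local systems of rank one. After suitable shifts, $\Hom^*(\gamma_i,\gamma_j)$ lies in degree $0$ for all $i<j$. These spaces and the identities span an algebra isomorphic to $\Lambda(D)$.
\end{lemma}
\begin{proof}
The curves cut $F(D)$ into one triangular disc for each triangle of $Q(D)$, and pieces meeting $\partial F(D)$. Every side of a triangular disc borders a piece of the second kind. So these discs are the only immersed polygons. In particular, there are no bigons.

By (F2), the spaces $\Hom^*(\gamma_i,\gamma_j)$ with $i<j$ have bases indexed by the arrows of $Q(D)$. In each triangle, the composite $\ominus\to\bullet\to\oplus$ is a non-zero multiple of the third basis element. Thus the degrees form a $1$-cocycle on $K(D)$, and the multiples form a $2$-cochain with values in $\mathbb C^*$. As $K(D)$ is contractible, shifts remove the degrees and rescaling removes the multiples.
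\end{proof}

\begin{proposition}\label{curves}
Each exceptional object $E$ of $\Db(\Lambda(D))$ determines a simple closed curve $X(E)$ on $F(D)$, with $X(P_i)=\gamma_i$. For every full exceptional sequence $(E_1,\dots,E_n)$, the curves $X_j=X(E_j)$ have the following properties.
\begin{enumerate}
\item They form a full collection $X$.
\item We have $i(X_j,X_k)=\dim\Hom^*(E_j,E_k)$ for $j<k$.
\item Mutations of the exceptional sequence induce Hurwitz moves on $X$.
\item We have $h(X)=h(\gamma(D))$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $\Lambda=\Lambda(D)$. Let $B$ be a strictly unital minimal model of the endomorphism $A_\infty$-algebra of $\bigoplus\gamma_i$. By Lemma \ref{directed}, its directed subalgebra is $\Lambda$. This gives an exact functor $\rho:\Db(\Lambda)\to\mathcal F$ with $\rho P_i=\gamma_i$.

The $\Lambda$-bimodule $B/\Lambda$ lies in degree $1$, so it is a shift of an ordinary bimodule. By (F3), it is the dual of $\Lambda$. Hence, for all objects $E,E'$, there is a long exact sequence
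\begin{equation}\label{les}
\cdots\to\Hom^p(E,E')\xrightarrow{\ \rho\ }\Hom^p(\rho E,\rho E')\to\Hom^{1-p}(E',E)^\vee\to\cdots .
\end{equation}

Let $E$ be exceptional. Then $\operatorname{End}^*(\rho E)$ is $\mathbb C$ in degrees $0$ and $1$ and vanishes otherwise, so $\rho E$ is indecomposable. It is not an arc. Indeed, an arc parallel to an unmarked boundary interval has non-zero morphisms to every arc ending on that boundary component, but has none to the image of $\rho$. By (F1) and (F2), the object $\rho E$ is a simple closed curve with a local system of rank one. Call this curve $X(E)$.

(1) For an arc $Y$, the parity of $\dim\Hom^*(Y,\rho E)$ is additive in $E$. For exceptional $E$, it is the intersection number of $Y$ and $X(E)$ modulo $2$. So $[E]\mapsto[X(E)]$ is given by a homomorphism $K_0(\Lambda)\to H_1(F(D))$. It maps the basis $[P_i]$ to a basis, and hence does the same for the basis $[E_j]$.

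(2) and (3). By \eqref{les}, the functor $\rho$ is bijective on $\Hom^*(E,E')$ whenever $\Hom^*(E',E)=0$. The curves $X_j$ are pairwise non-isotopic by (1), so (F2) gives (2). The left mutation of $E_{j+1}$ is the cone of the evaluation $\Hom^*(E_j,E_{j+1})\otimes E_j\to E_{j+1}$. By (F4), its curve is $T_{X_j}X_{j+1}$.

(4) This is the usual factorization of a spherical twist, compare \cite{HLS16}. Let $Y$ be a graded embedded arc. Let $R_j$ represent the functor $\Hom(\rho(-),Y)$ on the subcategory generated by $E_j,\dots,E_n$, and put $R_{n+1}=0$. Let $Y_j$ be the cone of $\rho R_j\to Y$.

The cone of $R_{j+1}\to R_j$ is right orthogonal to $E_{j+1},\dots,E_n$. So it has the form $V\otimes E_j$, for a graded vector space $V$. The octahedral axiom gives a triangle
\[
V\otimes\rho E_j\longrightarrow Y_{j+1}\longrightarrow Y_j\longrightarrow .
\]
The natural maps
\[
\Hom^*(E_j,R_{j+1})\to\Hom^*(\rho E_j,\rho R_{j+1}),\qquad \Hom^*(E_j,R_j)\to\Hom^*(\rho E_j,Y)
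\]
are bijective, the first by \eqref{les} and the second by definition. By the five lemma, $V\to\Hom^*(\rho E_j,Y_{j+1})$ is bijective. Thus the first map of the triangle is the evaluation.

By (F4), the object $Y_1$ is supported on $T_{X_1}\cdots T_{X_n}Y$. But $Y_1$ does not depend on the exceptional sequence. By (F1), the mapping classes $h(X)$ and $h(\gamma(D))$ agree on all embedded arcs. They are equal by the Alexander method.
\end{proof}

\begin{corollary}\label{converse}
If the singularities of $D$ and $D'$ have the same topological type, then there is an equivalence $\Db(\Lambda(D'))\to\Db(\Lambda(D))$ taking $P(D')$, up to shifts, to an iterated mutation of $P(D)$.
\end{corollary}
\begin{proof}
By Theorem \ref{classical} and Proposition \ref{curves}, we can identify $F(D')$ with $F(D)$ so that $\gamma(D')$ is the collection of an iterated mutation $(E_j)$ of $P(D)$. The functor $\rho$ is bijective on $\Hom^*(E_j,E_k)$ for $j<k$. By Lemma \ref{directed} for $D'$, after shifts $\bigoplus E_j$ is a tilting object with endomorphism algebra $\Lambda(D')$.
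\end{proof}

This corollary is a case of Seidel's invariance theorem for directed Fukaya categories \cite{Se08}.

\section{Scannable divides and their potentials}\label{scan}

Following \cite{CP00,FPST}, we call a divide \emph{scannable} with $m$ strands if it has the following form. Inside a vertical strip it consists of $m$ graphs of functions, whose crossings have distinct abscissae. On each side of the strip, some disjoint pairs of adjacent ends are joined by \emph{turns}, and the other ends run to the boundary without crossing.

The \emph{$i$-th level} is the $i$-th lowest point of the divide, taken over each point of the strip. The \emph{$i$-th row} lies between the levels $i$ and $i+1$. Reading the nodes from left to right, with $\sigma_i$ for a node in row $i$, gives a word $w(D)$.

The next lemma is essentially classical \cite{AC75,GZ74,CP00}. Its proof combines Gusein-Zade's Chebyshev substitution with A'Campo's blowing down.

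\begin{lemma}\label{existence}
Every topological type has a real morsification whose divide $D$ is scannable, with $w(D)=w_1\Delta w_2$.
\end{lemma}
\begin{proof}
Realize the type by branches $x=t^{n_i}$, $y=x\,p_i(t)$, where the $p_i$ are real polynomials. Put $m=\sum n_i$ and $q_i=p_i-p_i(0)/2$. Let $z_1(u),\dots,z_m(u)$ be the distinct Puiseux series $q_i(t)$ with $t^{n_i}=u$.

Add generic real multiples of $t^{Kn_i}$ and $t^{Kn_i+1}$ to $p_i$, with $K$ large. This does not change the type. For small $s>0$ and $u=\pm s$, it ensures that $z_j(u)$ and $z_k(u)$ have the same real part only if they are equal or conjugate.

Consider the curve with branches
\[
x=t^{n_i}+s^2t^{-n_i},\qquad z=q_i(t)+q_i(s^{2/n_i}/t).
\]
Both coordinates are real polynomials in $t+s^{2/n_i}/t$, and for $s=0$ we recover $z=p_i(t)$. Over $x=u+s^2/u$, the values of $z$ are $z_j(u)+\overline{z_j(u^*)}$. Here $u^*=s^2/\bar u$, and $z_j$ is continued along the ray through $u$.

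A difference $g=z_j-z_k$ has a leading term $cu^a$ with $a\geq 0$. If $a=0$, then $c$ is real and the two values never agree. If $a>0$, then near the origin $|g|$ increases strictly along rays, and $\arg g$ has positive derivative along circles. So the two values agree only where $|u|=s$ and $\operatorname{Re}g=0$, and these zeros are simple.

Hence over $-2s<x<2s$ the curve consists of $m$ real graphs crossing transversally. Over $x=\pm2s$, conjugate series give smooth turns. The curve has no other singular points, real or complex.

Put $y=(x-x_0)z$, with $x_0$ generic in $(-2s,2s)$. This adds an ordinary $m$-fold point over $x_0$. Perturb the polynomials giving $y$ so that all multiple points split into nodes. The $m$-fold point contributes a factor $\Delta$ to the word.

We have deformed the parametrization of the original germ, so the $\delta$-invariant is preserved, and there are $\delta$ real nodes. If $r$ is the number of branches, there are at least $\delta-r+1$ regions, each containing an extremum. This accounts for all $\mu=2\delta-r+1$ critical points.
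\end{proof}

\begin{proposition}\label{recognizable}
For every divide $D$, the collection $\gamma(D)$ is recognizable.
\end{proposition}
\begin{proof}
By Theorem \ref{classical}, we may assume that $D$ is as in Lemma \ref{existence}. Put $w=w(D)$. The levels give $m$ disjoint paths in $\Gamma(D)$. The remaining edges are rungs: two for each node and one for each turn. Thus $F(D)$ consists of $m$ discs, joined by one band for each rung.

The cyclic order agrees with the planar order at exactly one end of each edge. It follows that the two rungs of a node are attached to opposite sides of each of its two levels. It also follows that a rung is attached to the same side, left or right of the direction of increasing $x$, at both of its ends. So going around any disc, we meet one rung of each adjacent node from left to right, then the right turn if any, then the other rungs from right to left, then the left turn if any. Therefore
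\[
F(D)=F(\beta),\qquad \beta=\ell\,w\,r\,w^{\mathrm{rev}},
\]
where $\ell$ and $r$ record the turns and $w^{\mathrm{rev}}$ is $w$ read backwards. Since $w$ contains $\Delta$, we have $\beta=\Delta^2v$ for a positive word $v$.

The curves of $\gamma(D)$ in one row are the chords joining horizontally consecutive rungs. They form a non-crossing spanning tree of the corresponding column. Suppose that $a$ precedes $b$ in this row and that they share a rung. At an end of the rung, the corners of $a$, of $b$ and of the third face are in counterclockwise order, because their types are $(\ominus,\bullet,\oplus)$ or $(\bullet,\oplus,\ominus)$. Hence $T_ab$ can be pulled off the rung, and is the third chord. So each row gives an ordered tree.

The signs of the rows alternate, and curves of type $\bullet$ are pairwise disjoint. By exchanging disjoint curves, we can list first the rows of sign $\ominus$ and then those of sign $\oplus$, one row at a time. By Lemma \ref{trees}, the collection $\gamma(D)$ is equivalent to $\gamma(\beta)$. Now apply Lemma \ref{moves} and Theorem \ref{braidthm}.
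\end{proof}

\begin{proposition}\label{potentials}
For every divide $D$, the algebra $\Pi(\Lambda(D))$ is finite dimensional, the potential $S(D)$ is rigid, and $\HH^1(\Lambda(D))=0$.
\end{proposition}
\begin{proof}
These properties are derived invariants, by Lemma \ref{invariance} and the derived invariance of Hochschild cohomology. By Corollary \ref{converse} and Lemma \ref{existence}, we may assume that $D$ is scannable.

In $\Pi=\Pi(\Lambda(D))$, a path between two regions is represented, up to sign, by a walk in which each step crosses an edge of $D$ separating two regions. A step from $\oplus$ to $\ominus$ is an arrow $e$. A step from $\ominus$ to $\oplus$ is either of the two paths occurring in $r_e$. Such an edge runs along one level between two nodes. Call the abscissa of its left end the \emph{position} of the step.

Suppose that two consecutive steps cross edges with the same left end $p$, and that the region between them is the one immediately to the right of $p$. We call them a \emph{reducible pair}. Take the cyclic derivative of $S(D)$ with respect to an arrow joining $p$ to the first or last region of the pair, as appropriate. It shows that the pair equals, up to sign, the pair passing through the region to the left of $p$. If there is no such region, the pair is zero. This replacement lowers the positions of both steps.

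Every step borders the region immediately to the right of its left end, and no edge of that region starts further left. Hence a step which is neither first nor last either belongs to a reducible pair or has a neighbour of strictly larger position.

In a walk without reducible pairs, the positions therefore first decrease strictly and then increase strictly, with at most one repetition in between. Such walks have bounded length, so $\Pi$ is finite dimensional. In a closed walk, a step of largest position always belongs to a reducible pair. As replacements cannot continue forever, every cycle vanishes up to cyclic equivalence. Thus $S(D)$ is rigid.

Finally, $Q(D)$ has no multiple arrows. Indeed, two regions in adjacent rows share at most one edge, and the regions around a node are distinct. So a derivation of $\Lambda(D)$ which kills the vertex idempotents multiplies each arrow by a scalar. The sums of these scalars along the two paths of $r_e$ agree. Assigning to $e$ the negative of this sum gives a $1$-cocycle on $K(D)$. It is a coboundary, so the derivation is inner.
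\end{proof}

\section{The proofs of Theorems \ref{main} and \ref{torelli}}\label{proofs}

Theorem \ref{main} follows at once from Theorem \ref{torelli} and the next proposition, which we prove in Section \ref{last}.

\begin{proposition}\label{derived}
If $Q(D)\mut Q(D')$, then $\Db(\Lambda(D))\simeq\Db(\Lambda(D'))$.
\end{proposition}

\subsection{Proof of Theorem \ref{torelli}}
One implication is Corollary \ref{converse}. For the other, let $\Psi:\Db(\Lambda(D'))\to\Db(\Lambda(D))$ be an equivalence. Let $X$ be the collection on $F(D)$ attached to the full exceptional sequence $\Psi P(D')$.

The functor $\Psi$ commutes with mutations and preserves dimensions of morphism spaces. By Proposition \ref{curves}, applied to both divides, $X$ is similar to $\gamma(D')$. By Proposition \ref{recognizable}, there is an orientation preserving embedding $\varphi:F(D')\to F(D)$ with $\varphi(\gamma(D'))=X$.

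Both collections are full, so $\varphi$ is bijective on $H_1$. By Lemma \ref{subsurface}, it is isotopic to a homeomorphism. By Proposition \ref{curves}~(4),
\[
\varphi\,h(\gamma(D'))\,\varphi^{-1}=h(X)=h(\gamma(D)).
\]
Thus the two Milnor open books are isomorphic, and a homeomorphism of $S^3$ takes one link to the other. Each germ is the cone on its link, so the singularities have the same topological type. \qed

\subsection{The proof of Proposition \ref{derived}}\label{last}
By Proposition \ref{potentials}, the potential $S(D)$ is rigid. Perform the given mutations as graded left mutations of the graded quiver with potential of $\Lambda(D)$. We arrive at the quiver $Q'=Q(D')$, with some rigid potential $\widetilde S$ and some grading $\widetilde d$ for which $\widetilde S$ has degree $1$. We compare these with the potential $S'=S(D')$ and the grading $d'$ of $\Lambda(D')$.

{\bf Step 1.} Let $G$ be the product of the general linear groups of the arrow spaces of $Q'$, with Lie algebra $\mathfrak g$. Let $V$ be the space of cubic potentials, up to cyclic equivalence. The length of every cycle of $Q'$ is divisible by $3$.

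If a potential with cubic part $S_3$ is rigid, then $V$ is spanned by the elements $a\,\partial_bS_3$, with $a$ and $b$ parallel arrows. This means that $\mathfrak g\,S_3=V$, so the $G$-orbit of $S_3$ is Zariski open. By Proposition \ref{potentials}, the potential $S'$ is rigid too, and there is only one open orbit. So there is $g\in G$ such that $g\widetilde S$ has cubic part $S'$.

{\bf Step 2.} Regard a grading as the element of $\mathfrak g$ which multiplies each arrow by its degree. Then $\eta=g\widetilde d g^{-1}-d'$ annihilates $S'$, that is,
\[
\sum_e\eta(e)\,r_e+\sum_e e\,\eta(r_e)=0 .
\]
Thus $\eta$ preserves the span of the relations, and defines a derivation of $\Lambda(D')$ which kills the vertex idempotents. This derivation is inner by Proposition \ref{potentials}. So there is a function $c$ on the vertices such that $\eta$ multiplies each arrow $i\to j$ of $\Lambda(D')$ by $c(j)-c(i)$.

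Let $\partial c\in\mathfrak g$ act by this formula on all arrows of $Q'$. It annihilates $S'$. Hence $\eta'=\eta-\partial c$ satisfies $\sum_e\eta'(e)\,r_e=0$. The $r_e$ are linearly independent, so $\eta'=0$.

{\bf Step 3.} The element $g\widetilde dg^{-1}=d'+\partial c$ is scalar on each arrow space. It therefore equals $\widetilde d$, and $g$ preserves degrees. Since $\widetilde d-d'$ is integer valued and $Q'$ is connected, we may take $c$ integer valued.

A cycle of length $3k$ now has degree $k$ for $\widetilde d$. As $\widetilde S$ has degree $1$, it is cubic, and $g\widetilde S=S'$. So $(Q',\widetilde S,\widetilde d)$ and $(Q',S',d')$ agree up to graded right equivalence and a coboundary. The Jacobian algebras are finite dimensional by Proposition \ref{potentials}, and Theorem \ref{AO} completes the proof. \qed

\end{document}
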